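\documentclass[11pt,a4paper]{article}
\usepackage{amsthm,amsmath,amssymb}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{rem}{Remark}[section]
\newtheorem{defi}{Definition}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\np}{\nabla^\perp}
\newcommand{\one}{\mathbf{1}}
\title{\textbf{Vortex patches and their viscous layers\\ on long time scales}}
\author{Claude}
\date{Autonomous unpublished manuscript}

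\begin{document}
\maketitle

\begin{abstract}
We consider the planar Navier--Stokes equations with small viscosity $\nu$, starting from an energetically stable vortex patch in rigid motion. We prove that the solution remains the moving patch, smoothed by an explicit error-function layer of width $\sqrt{\nu t}$. This holds up to a fixed fraction of the diffusive time $1/\nu$ for travelling pairs, and up to time $\nu^{-\beta}$, for any $\beta<5/9$, for rotating patches. We also compute the viscous correction to the speed. A Kirchhoff ellipse with semi-axes $a,b$ and aspect ratio below $4.61$ lags behind its inviscid motion by the angle $4\nu t^2/(a+b)^2$. Its inviscid limit therefore holds on $[0,T]$ exactly when $T\ll\nu^{-1/2}$.
\end{abstract}

\section{Introduction and overview of the results}

The subject of this paper is the vorticity equation
\begin{equation}\label{NS}
\partial_t\omega^\nu+u^\nu\cdot\nabla\omega^\nu=\nu\Delta\omega^\nu,\qquad u^\nu=\np G\omega^\nu ,
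\end{equation}
with a vortex patch as initial datum. Here $0<\nu\le1$, $\np=(\partial_2,-\partial_1)$, and $G$ denotes both the Green function of $-\Delta$ and the associated integral operator.

Sueur \cite{Sueur} showed that viscosity turns the jump of the vorticity into a layer of width $\sqrt{\nu t}$ carried by the Euler flow. He proposed that this picture is valid for $t\ll1/\nu$. His stability theorem, however, is proved on a fixed time interval. The same is true of the estimates in \cite{CW,Danchin,AD,Masmoudi,LSZ}, and the underlying Gronwall arguments reach at best times of order $\log(1/\nu)$. Longer times call for an assumption on the patch, since the Euler flow may be unstable or may stretch the boundary. We treat patches that move rigidly and are stable, in two settings.
\begin{itemize}
\item[(T)] \textbf{Travelling pairs.} The vorticity is odd in $x_2$. We work in $\cD=\{x_2>0\}$, with $\omega^\nu=0$ on $\partial\cD$, and set
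$$G(x,x')=\frac1{4\pi}\log\Big(1+\frac{4x_2x_2'}{|x-x'|^2}\Big),\qquad V(x)=-x_2,\qquad R_\alpha x=x+\alpha e_1 .$$
\item[(R)] \textbf{Rotating patches.} Here $\cD=\R^2$, $G(x,x')=-\frac1{2\pi}\log|x-x'|$, $V(x)=|x|^2/2$, and $R_\alpha$ is the counterclockwise rotation of angle $\alpha$.
\end{itemize}
In both cases the group $R_\alpha$ is generated by $-\np V$, and $\Delta V$ is a constant.

\subsection{The inviscid case}

\begin{defi}[V-states]\label{defV}
Let $A$ be a bounded domain with $\overline A\subset\cD$, whose boundary $\Gamma$ is a smooth Jordan curve. We call $A$ a V-state of speed $c>0$ if, for some $\mu\in\R$, the function
$$\Psi:=G\one_A+cV-\mu$$
vanishes on $\Gamma$. In case (T) we require $\mu>0$. In case (R) we require that $c<1/2$ and that $A$ is invariant under $R_{2\pi/m}$ for some fixed $m\ge2$.
\end{defi}

Then $\omega^0(t)=\one_{R_{ct}A}$ solves the Euler equations. In case (R) a function is called \emph{symmetric} if it is invariant under $R_{2\pi/m}$. In case (T) this word imposes no condition.

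Since $-\Delta\Psi=1-c\Delta V>0$ in $A$, we have $\Psi>0$ in $A$, and $n:=\nabla\Psi$ does not vanish on $\Gamma$. We parametrize $\Gamma$ by the time $\theta\in\R/\Lambda\Z$ of the flow of $\np\Psi$, so that $d\theta=ds/|n|$. The bracket $\langle\cdot,\cdot\rangle$ is the scalar product of $L^2(d\theta)$. Let $\kappa$ be the mean value of $|n|^2$. By the divergence theorem,
\begin{equation}\label{kappa}
\kappa\Lambda=\oint|n|\,ds=(1-c\Delta V)|A| .
\end{equation}
For a function $h$ on $\Gamma$ we set
$$\cS h(x):=\oint G(x,x(\theta))h(\theta)\,d\theta,\qquad Sh:=(\cS h)|_\Gamma,\qquad \cL:=\mathrm{Id}-S .$$

\begin{defi}[Stability]\label{defS}
A V-state is stable if $V|_\Gamma$ is not constant, and $\langle h,\cL h\rangle>0$ for every nonzero symmetric $h\in L^2(d\theta)$ orthogonal to $1$, $V$ and $\partial_\theta V$.
\end{defi}

This is the classical second variation criterion of Kelvin and Arnold \cite{Arnold,Wan,Tang,CJ}. It says that the energy has a nondegenerate maximum among nearby contours of the same area and impulse, modulo the group. The first condition excludes the disc, for which \eqref{NS} reduces to the heat equation.

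\begin{prop}\label{examples}
The following V-states are stable.
\begin{enumerate}
\item The Kirchhoff ellipses with semi-axes $a>b$ such that $q:=\frac{a-b}{a+b}$ satisfies $q^2<\sqrt2-1$, that is $a/b<4.61\ldots$ Here $m=2$ and $c=ab/(a+b)^2$.
\item For each $m\ge2$, the $m$-fold V-states of Burbea \cite{Burbea,HMV} with small nonzero amplitude.
\item The travelling pairs of Hmidi and Mateu \cite{HM}, when the two patches are sufficiently far apart.
\end{enumerate}
\end{prop}

The ellipses with $a/b>3$ are unstable to odd modes \cite{Love}. These modes are never excited here, because \eqref{NS} preserves the symmetry.

\subsection{The viscous case}

For $x$ near $\Gamma$, let $\theta(x)$ be the parameter of the closest point of $\Gamma$. Let $\cT$ be a thin tube $\{|\Psi|<\eta\}$ around $\Gamma$, which will be fixed in Section \ref{static}. Let $\Phi$ be the standard normal distribution function. We define
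\begin{equation}\label{profile}
\sigma(t,\theta)^2:=2\nu\int_0^t|n|^2(\theta-t')\,dt',\qquad
\omega_{\rm app}(t,x):=\begin{cases}\Phi\Big(\dfrac{\Psi(x)}{\sigma(t,\theta(x))}\Big)&\text{in }\cT,\\[2mm] \one_A(x)&\text{elsewhere.}\end{cases}
\end{equation}
As a function $\Omega$ of $t$, $\theta$ and $X=\Psi/\sqrt{\nu t}$, this profile solves
$$|n|^2\partial_X^2\Omega+\tfrac X2\partial_X\Omega=t(\partial_t+\partial_\theta)\Omega ,$$
which is the vorticity form of the leading profile equation of \cite{Sueur}. For small $t$ the layer has uniform thickness. For large $t$ one has $\sigma^2=2\kappa\nu t+O(\nu)$, so the vorticity is homogenized along the streamlines, as in \cite{RY}.

\begin{theo}\label{main}
Let $A$ be a stable V-state and let $\omega^\nu$ be the solution of \eqref{NS} with datum $\one_A$. Set
$$T_\nu:=\tau_0/\nu\ \text{ in case (T)},\qquad T_\nu:=\nu^{-\beta}\ \text{ in case (R)},$$
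where $\tau_0>0$ is a small constant depending on $A$, and $\beta<5/9$ is arbitrary. There are constants $\gamma=\gamma(A)\in\R$ and $C,\nu_0>0$ such that, for $0<\nu\le\nu_0$, there is $\alpha\in C^1([0,T_\nu])$ with $\alpha(0)=0$ and, for $0<t\le T_\nu$,
\begin{align}
\big\|\omega^\nu(t,R_{\alpha(t)}\,\cdot)-\omega_{\rm app}(t)\big\|_{L^1(\cD)}&\le C(\nu t)^{3/4}|\log\nu t|,\label{main1}\\
|\alpha'(t)-c-\gamma\nu t|&\le C\big((\nu t)^{5/4}|\log \nu t|+\nu\big).\label{main2}
\end{align}
The constants $C$ and $\nu_0$ depend only on $A$ and $\beta$. The number $\gamma$ is given by \eqref{gamma}.
\end{theo}

The layer $\omega_{\rm app}-\one_A$ has $L^1$ norm of order $(\nu t)^{1/2}$. Thus \eqref{main1} identifies it with a relative error that tends to zero with $\nu t$, however large $t$ is. Two sharp statements follow. The first says that $1/\nu$ is the exact lifetime of a stable pair.

\begin{theo}\label{pairs}
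For a stable travelling pair there is $C$ such that, for $0<\nu\le\nu_0$ and all $t>0$,
$$C^{-1}\min(\sqrt{\nu t},1)\le\inf_{\alpha\in\R}\|\omega^\nu(t)-\one_{R_\alpha A}\|_{L^1(\cD)}\le C\min(\sqrt{\nu t},1).$$
\end{theo}

The second says that the inviscid limit itself can break down much earlier, through a loss of phase.

\begin{theo}\label{kirchhoff}
Let $A$ be one of the ellipses of Proposition \ref{examples}. Then $\gamma=-8/(a+b)^2$. As $\nu\to0$, uniformly for $t\sqrt\nu$ bounded,
$$\big\|\omega^\nu(t)-\one_{R_{\bar\alpha(t)}A}\big\|_{L^1}\to0,\qquad\text{where }\ \bar\alpha(t):=\frac{ab\,t-4\nu t^2}{(a+b)^2}.$$
Moreover, for any family of times $T^\nu>0$,
$$\sup_{0\le t\le T^\nu}\|\omega^\nu(t)-\omega^0(t)\|_{L^1}\to0\quad\Longleftrightarrow\quad T^\nu\sqrt\nu\to0 .$$
\end{theo}

The closest long-time results concern data that are point vortices or circular filaments. See Gallay and \v Sver\'ak \cite{GS} for rings, Dolce and Gallay \cite{DG} for dipoles, and Dolce and Donati \cite{DD} for vortex crystals. The last two papers reach the times $\nu^{-\beta}$, $\beta<1$, by combining Arnold's principle with expansions of arbitrarily high order around Gaussian vortices. For a global maximizer of the energy, compactness arguments like those of \cite{BNL} indicate closeness to the set of maximizers when $\nu t$ is small, but they give no rate, profile or position. For rotating patches the variational estimates of \cite{Wan,Tang,CJ} require, even when $\nu=0$, that the vorticity stays near the patch. To our knowledge, Theorem \ref{main} is the first description of a non-circular viscous patch on time scales that are powers of $1/\nu$.

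Our proof uses no expansion beyond the leading order. The main tool is Arnold's functional corrected by the entropy $\int\sigma I(\omega)$, where $I$ is the Gaussian isoperimetric function, familiar from \cite{Bobkov,BL}. The time derivative of this entropy is a Modica--Mortola energy, which we bound from below by a calibration, as in \cite{FLS}. The lower bound cancels, exactly at leading order, the viscous growth of Arnold's functional. In case (R) we must also keep vorticity away from infinity, where $\Psi$ has the wrong sign. For this we build an almost invariant curve by one step of averaging along a Diophantine streamline, and we use nested cut-offs in the manner of \cite{MP}.

\begin{rem}\rm
In case (R) we do not reach the diffusive time, and we do not claim that $5/9$ is optimal. This restriction is used only in Section \ref{confinement}.
\end{rem}

\section{Compendium on stable V-states}

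From now on $A$ is a stable V-state, except in Section \ref{proofex}. Implicit constants depend on $A$ and $\beta$, but never on $\nu$ or on time. We write
$$\eps:=\sqrt{\nu t},\qquad \ell:=|\log\eps| ,$$
and $\eps$ is always small.

\subsection{Coordinates and weights}

The function $\Psi$ is locally $C^{1,1}$, and it is smooth up to $\Gamma$ from each side. Fix $\eta_0\in(0,1)$ so small that $(\theta,y):=(\theta(x),\Psi(x))$ are coordinates on a neighbourhood of the closure of a tube $\cT_0=\{|y|<\eta_0\}$ around $\Gamma$. The tube $\cT=\{|y|<\eta\}$ will have $\eta\le\eta_0/2$. We have
\begin{equation}\label{jac}
dx=j\,d\theta\,dy,\qquad j=1+O(|y|),\qquad \np\Psi\cdot\nabla=j^{-1}\partial_\theta ,
\end{equation}
where $j$ is Lipschitz and piecewise smooth. Fix a symmetric $\chi\in C_c^\infty(\cT_0)$ with $0\le\chi\le1$ and $\chi=1$ for $|y|\le\eta_0/2$. A function $g$ on $\Gamma$ is extended by $\tilde g(x):=\chi(x)g(\theta(x))$. The normal derivative of $\tilde g$ vanishes on $\Gamma$, so $\int_A\Delta\tilde g=0$. For $\phi\in C^1$ and smooth $\varphi$, the divergence theorem gives
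\begin{equation}\label{stokes}
\int_A\np\phi\cdot\nabla\varphi=-\langle\phi,\partial_\theta\varphi\rangle .
\end{equation}

We use the weight $w:=1+|V|$, and the function $d$ equal to $|\Psi|$ in $\cT$ and to $w$ in $\cT^c:=\cD\setminus\cT$.

In case (T) the maximum principle gives $\Psi<0$ outside $\overline A$. Since $G\one_A\to0$ at infinity, $|\Psi|\gtrsim w$ in $\cT^c$. In case (R) this bound and the sign condition hold on $U:=A\cup\cT_0$, while $\Psi$ is positive near infinity. For $0\le\omega\le1$ we set
$$f:=\omega-\one_A,\qquad B:=0\ \text{ in case (T)},\qquad B:=\int_{U^c}w\,\omega\ \text{ in case (R)} .$$
In both cases, for some $c_\eta>0$,
\begin{equation}\label{outside}
-\int_{\cT^c}\Psi f\ge c_\eta\int_{\cT^c}w|f|-CB .
\end{equation}
Finally, $|G(x,x')|\lesssim1+\log_+\frac1{|x-x'|}+\log w(x)+\log w(x')$. Hence, if $|r|\le1$,
\begin{equation}\label{Gbound}
\int|G(x,x')|\,|r(x')|\,dx'\lesssim w(x)\big(\|wr\|_{L^1}+\|r\|_{L^1}^{1/2}\big).
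\end{equation}

\subsection{The linearized operator}

The kernel of $S$ differs from $-\frac1{2\pi}\log|2\sin(\pi(\theta-\theta')/\Lambda)|$ by a smooth function. Therefore
\begin{equation}\label{Sdec}
S=S_0+S_1,
\end{equation}
where $S_1$ has a smooth kernel and $S_0$ is the Fourier multiplier $1/(2|\xi|)$ on the nonzero frequencies $\xi\in\frac{2\pi}\Lambda\Z$, and zero on constants.

\begin{lem}\label{linear}
There is a smooth symmetric function $g_*$ on $\Gamma$ such that
$$\langle V,\partial_\theta g_*\rangle=1,\qquad \cL\partial_\theta g_*=p_*|_\Gamma,\quad\text{where } p_*=\lambda_0+\lambda_1V\ \text{ with }\lambda_0,\lambda_1\in\R .$$
For any such function there is $c_0\in(0,1)$ such that every symmetric $h$ satisfies
\begin{equation}\label{coer}
\langle h,\cL h\rangle\ge c_0\|h\|_{L^2}^2-C\big(\langle h,1\rangle^2+\langle h,V\rangle^2+\langle h,g_*\rangle^2\big).
\end{equation}
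\end{lem}

\begin{proof}
The field $\np V\cdot\nabla$ commutes with $G$ and annihilates $V$. Moreover $\nabla\one_A$ is the measure $n\,d\theta$ on $\Gamma$, and $\np V\cdot n=-\partial_\theta V$. Applying $\np V\cdot\nabla$ to the definition of $\Psi$ thus gives $\cL\partial_\theta V=0$.

Let $E_0$ be the space of symmetric functions orthogonal to $1,V,\partial_\theta V$. Since $S$ is compact, $\cL$ is coercive on $E_0$. Choose a smooth symmetric $k_0$ with mean zero and $\langle k_0,V\rangle=1$. By the Lax--Milgram theorem there is $k_1\in E_0$ such that $\cL(k_0+k_1)\perp E_0$. This function is also orthogonal to $\partial_\theta V$, so it is a combination of $1$ and $V$. By \eqref{Sdec}, $k_0+k_1$ is smooth. We take for $g_*$ one of its primitives.

Now write $h=h_0+h_1+z\,\partial_\theta V$, with $h_0\in E_0$ and $h_1\in{\rm span}(1,V)$. Then $\langle h,\cL h\rangle\ge C^{-1}\|h_0\|^2-C\|h_1\|^2$. Since $\langle\partial_\theta V,g_*\rangle=-1$, we have $|z|\lesssim|\langle h,g_*\rangle|+\|h_0\|+\|h_1\|$. This gives \eqref{coer}.
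\end{proof}

\subsection{Proof of Proposition \ref{examples}}\label{proofex}

\textbf{Ellipses.} Inside the ellipse, $G\one_A={\rm const}-(bx_1^2+ax_2^2)/(2(a+b))$. With $c=ab/(a+b)^2=(1-q^2)/4$ this gives
\begin{equation}\label{Psiell}
\Psi=\frac{abc}2\Big(1-\frac{x_1^2}{a^2}-\frac{x_2^2}{b^2}\Big)\quad\text{in }A,\qquad x(\theta)=(a\cos\tau,b\sin\tau),\quad\tau=c\theta .
\end{equation}
In complex notation, the difference of the points with parameters $\tau,\tau'$ is $\frac{a+b}2(e^{i\tau}-e^{i\tau'})(1-qe^{-i(\tau+\tau')})$. Expanding the logarithm, we find for $k\ge1$
\begin{equation}\label{love}
S\cos k\tau=\frac{2(1+q^k)}{k(1-q^2)}\cos k\tau,\qquad S\sin k\tau=\frac{2(1-q^k)}{k(1-q^2)}\sin k\tau .
\end{equation}
The functions $1,V,\partial_\theta V$ span the modes $0$ and $2$, so only the even modes $k\ge4$ remain. The largest of their eigenvalues is less than $1$ exactly when $q^4+2q^2<1$.

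\textbf{Nearly circular patches.} Suppose that $\Gamma$, after a translation, tends to the unit circle in $C^1$, with angular parameter $\tau$, and that $|n|\to n_0>0$ uniformly. On functions of mean zero, the form $\langle h,Sh\rangle$ then converges in norm to the form with eigenvalues $1/(2n_0|k|)$ on $e^{ik\tau}$.

By \cite{HMV}, Burbea's V-states have a smooth boundary of the form $e^{i\tau}(1+\delta e^{-im\tau}+o(\delta))$ in $C^1$, and $c\to(m-1)/(2m)$ as $\delta\to0$. So $n_0=1/(2m)$, and the span of $1,V,\partial_\theta V$ tends to that of $1,\cos m\tau,\sin m\tau$. The remaining symmetric modes have $|k|\ge2m$, with eigenvalues at most $1/2$.

By the main theorem of \cite{HM} and the remark following it, after rescaling, there is for every large $H$ a travelling pair whose upper boundary is $He_2$ plus a curve tending to the unit circle in $C^{1,1/2}$. One finds $c\sim1/(4H)$, $\mu\sim\frac12\log H$ and $n_0=1/2$. The boundary is smooth by the usual bootstrap: if $\Gamma$ is $C^{k,1/2}$, then $\Psi$ is $C^{k+1,1/2}$ in $\overline A$, and so is its regular level set $\Gamma$. On $\Gamma\times\Gamma$ the image part of $G$ is a constant plus $O(1/H)$. The constraints tend to the modes $|k|\le1$, and the other eigenvalues are at most $1/2$. \qed

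\section{Internal transition layer profiles}

\subsection{The thickness of the layer}

By \eqref{profile}, $\sigma^2=2\kappa\nu t+\nu\varsigma(t,\theta)$, where $\varsigma$ has mean zero in $\theta$, is periodic in $t$, and vanishes at $t=0$. So $\varsigma$ and its $\theta$-derivatives are $O(\min(t,1))$, and $\partial_t\varsigma=O(1)$. We extend $\sigma$ to $\cD$ by
$$\sigma^2:=2\kappa\nu t+\nu\chi(x)\varsigma(t,\theta(x)),$$
and we set $\tilde n:=\chi\nabla\Psi$. Since $(\partial_t+\partial_\theta)\sigma^2=2\nu|n|^2$ on $\Gamma$, we have
\begin{equation}\label{sigma}
\begin{gathered}
\sigma\asymp\eps,\qquad|\nabla\sigma|\lesssim\nu/\eps,\qquad|\Delta\sigma|\lesssim\eps,\\
(\partial_t+\np\Psi\cdot\nabla)\sigma=\nu|\tilde n|^2/\sigma+O(\nu d/\eps)\quad\text{on }{\rm supp}\,\chi .
\end{gathered}
\end{equation}
Outside ${\rm supp}\,\chi$, the function $\sigma$ depends only on $t$ and is increasing.

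The layer $f_\sigma:=\omega_{\rm app}-\one_A$ is odd in $y$, and $|f_\sigma|\le e^{-y^2/(C\eps^2)}$. In particular $\int pf_\sigma=O(\eps^2)$ for Lipschitz $p$. We also need a version for singular functions.

\begin{lem}\label{odd}
If $|p(x)|+|\nabla p(x)|\le1+|x-x_0|^{-1}$ in $\cT$ for some point $x_0$, then $|\int pf_\sigma|\lesssim\eps^2\ell$.
\end{lem}

\begin{proof}
For $0<y<\eta$,
$$\oint|(jp)(\theta,y)-(jp)(\theta,-y)|\,d\theta\lesssim\int_{\cT\cap\{|\Psi|<y\}}\big(1+|x-x_0|^{-1}\big)dx\lesssim y\log(2/y).$$
Multiply by the Gaussian bound for $f_\sigma$ and integrate in $y$.
\end{proof}

\subsection{A one-dimensional model}

Let $I:=\Phi'\circ\Phi^{-1}$ on $[0,1]$. This function is concave and symmetric about $1/2$. It vanishes at $0$ and $1$, and it satisfies $I'=-\Phi^{-1}$ and $I''=-1/I$. For $\sigma>0$, $y\in\R$ and $s\in[0,1]$, define
$$\fb_\sigma(y,s):=\int_{\Phi(y/\sigma)}^s\big(\sigma\Phi^{-1}(s')-y\big)\,ds'\ge0 .$$
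A direct integration gives
\begin{equation}\label{breg}
\fb_\sigma(y,s)=y(\one_{y>0}-s)-\sigma I(s)+\sigma\mathfrak g(y/\sigma),
\end{equation}
where $\mathfrak g(z):=\Phi'(z)-|z|\Phi(-|z|)$ is positive, has Gaussian decay, and satisfies $\int_\R\mathfrak g=1/2$. We allow $\sigma=0$, with $\fb_0(y,s)=y(\one_{y>0}-s)$ and $\Phi(y/0)=\one_{y>0}$.

\begin{lem}\label{oneD}
Let $s:(-\eta,\eta)\to[0,1]$ be measurable. Set $r=s-\Phi(y/\sigma)$ and $E=\int\fb_\sigma(y,s(y))\,dy$. Then
$$\Big(\int r\,dy\Big)^2\le2E,\qquad\Big(\int|r|\,dy\Big)^2\le4E,\qquad\int|y||r|\,dy\lesssim E+\sigma\sqrt E .$$
\end{lem}

\begin{proof}
For $\lambda\in\R$, the function $s\mapsto\lambda(s-\Phi(y/\sigma))-\fb_\sigma(y,s)$ is maximal at $s=\Phi((y+\lambda)/\sigma)$. Its maximum is
$$\fb^*(y,\lambda)=\int_0^\lambda\Big(\Phi\Big(\frac{y+\lambda'}\sigma\Big)-\Phi\Big(\frac y\sigma\Big)\Big)d\lambda'\ge0,\qquad\text{and}\quad\int_\R\fb^*(y,\lambda)\,dy=\frac{\lambda^2}2 .$$
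Hence $\lambda\int r\le E+\lambda^2/2$ and $|\lambda|\int|r|\le E+\lambda^2$. Optimizing in $\lambda$ gives the first two bounds.

The third bound is trivial if $\sigma=0$. Otherwise take $\lambda=\pm\delta|y|$ with $0<\delta\le1/2$. Then $\fb^*\le\delta^2y^2\sigma^{-1}\Phi'(y/2\sigma)$, so $\int|y||r|\le E/\delta+C\delta\sigma^2$. Choose $\delta=\min(1/2,\sqrt E/\sigma)$.
\end{proof}

\subsection{Static estimates}\label{static}

Let $\omega:\cD\to[0,1]$ be symmetric and $f=\omega-\one_A$. Let $\sigma$ be either the function above or zero; in the second case $f_\sigma=0$. We define
$$r:=f-f_\sigma,\qquad h(\theta):=\int_{-\eta}^\eta r\,dy,\qquad\rho(\theta):=\int_{-\eta}^\eta|r|\,dy,$$
$$N_\sigma:=\int_\cT\fb_\sigma(\Psi,\omega)\,dx+\int_{\cT^c}w|f|\,dx .$$
Lemma \ref{oneD} gives
\begin{equation}\label{controls}
\|\rho\|_{L^2}^2\lesssim N_\sigma,\qquad\|wr\|_{L^1}\lesssim N_\sigma^{1/2}+N_\sigma,\qquad\int d\,|r|\lesssim N_\sigma+\eps N_\sigma^{1/2}.
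\end{equation}

\begin{prop}\label{coercive}
One can fix $\eta$, and then $\delta_0,c_1>0$, so that whenever $\|wf\|_{L^1}+\eps\le\delta_0$,
\begin{multline*}
\int_\cT\fb_\sigma(\Psi,\omega)-\int_{\cT^c}\Psi f-\frac12\int r\,Gr\\
\ge c_1N_\sigma-C\Big(B+\eps^4+\Big(\int f\Big)^2+\Big(\int Vf\Big)^2+\Big(\int\tilde g_*f\Big)^2\Big).
\end{multline*}
\end{prop}

\begin{proof}
\textbf{Step 1: inside the tube.} For $x,x'\in\cT$ we have $|x-x'|\gtrsim|\theta-\theta'|$, and $|x-x'|$ differs from $|x(\theta)-x(\theta')|$ by $O(\eta)$. Hence
$$\big|G(x,x')j(x)j(x')-G(x(\theta),x(\theta'))\big|\lesssim\log\Big(1+\frac\eta{|\theta-\theta'|}\Big)+\eta\big(1+\big|\log|\theta-\theta'|\big|\big).$$
The $L^1$ norm of the right side tends to zero with $\eta$. By Young's inequality,
$$\iint_{\cT\times\cT}G\,r\,r'=\langle h,Sh\rangle+o_{\eta\to0}(1)\|\rho\|_{L^2}^2 .$$
By Lemma \ref{oneD} and \eqref{jac}, $\frac12\|h\|^2\le(1+C\eta)\int_\cT\fb_\sigma$ and $\|\rho\|^2\le8\int_\cT\fb_\sigma$. The function $h$ is symmetric, so \eqref{coer} applies. We can therefore fix $\eta$ such that
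$$\frac12\iint_{\cT\times\cT}G\,r\,r'\le\Big(1-\frac{c_0}2\Big)\int_\cT\fb_\sigma+C\sum_{p\in\{1,V,\tilde g_*\}}\langle h,p\rangle^2 .$$

\textbf{Step 2: the constraints.} For each of these three functions $p$, \eqref{controls} gives
$$\langle h,p\rangle=\int pr+O\Big(\int d|r|\Big)=\int pf+O(N_\sigma+\eps^2).$$
By \eqref{breg}, $N_\sigma\lesssim\|wf\|_{L^1}+\eps^2\lesssim\delta_0$. So the terms $N_\sigma^2$ can be absorbed when $\delta_0$ is small.

\textbf{Step 3: outside the tube.} By \eqref{Gbound}, the rest of $\int rGr$ is $O(\delta_0^{1/2})\int_{\cT^c}w|f|$. We conclude with \eqref{outside}, after decreasing $\delta_0$.
\end{proof}

\section{Dynamic estimates}\label{dynamic}

\subsection{The moving frame}

The solution $\omega^\nu$ is smooth for $t>0$. It is symmetric, takes values in $[0,1]$ on $\cD$, and has Gaussian decay together with its derivatives. It is continuous up to $t=0$ in $L^1(w\,dx)$. Set $\omega(t,x):=\omega^\nu(t,R_{\alpha(t)}x)$ and $f=\omega-\one_A$. Then
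\begin{equation}\label{moving}
\partial_t\omega+(\np\Psi+v)\cdot\nabla\omega=\nu\Delta\omega,\qquad v:=\np Gf+(\alpha'-c)\np V .
\end{equation}
For smooth $\varphi$ supported in ${\rm supp}\,\chi$, formula \eqref{stokes} and the symmetrization of \cite{Schochet} give
\begin{multline}\label{weak}
\frac d{dt}\int\varphi f=\int f\,\cW\varphi+(\alpha'-c)\Big(-\langle V,\partial_\theta\varphi\rangle+\int f\,\np V\cdot\nabla\varphi\Big)\\
+\iint K_\varphi(x,x')f(x)f(x')+\nu\int\omega\,\Delta\varphi .
\end{multline}
Here
\begin{gather*}
\cW\varphi:=\np\Psi\cdot\nabla\varphi-\cS\big(\partial_\theta(\varphi|_\Gamma)\big),\\
K_\varphi(x,x'):=\tfrac12\big(\np_xG(x,x')\cdot\nabla\varphi(x)+\np_{x'}G(x,x')\cdot\nabla\varphi(x')\big).
\end{gather*}
The function $\cW\varphi$ is bounded, continuous and piecewise smooth, with trace $\cL\partial_\theta\varphi$ on $\Gamma$. Moreover
\begin{equation}\label{K}
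|K_\varphi|\lesssim\|\varphi\|_{C^2},\qquad|\nabla_{x'}K_\varphi|\lesssim\|\varphi\|_{C^2}\big(1+|x-x'|^{-1}\big)\quad\text{for }x'\in\cT .
\end{equation}

We define $\alpha$ by $\alpha(0)=0$ and the condition
\begin{equation}\label{ortho}
\int\tilde g_*f(t)=0 .
\end{equation}
The left side is a $C^1$ function of $(t,\alpha)$, and its $\alpha$-derivative is $-1+O(\|f\|_{L^1})$. After decreasing $\delta_0$, the implicit function theorem defines $\alpha\in C^1$ as long as $\|wf\|_{L^1}\le\delta_0$. Taking $\varphi=\tilde g_*$ in \eqref{weak}, and recalling that $\int_A\Delta\tilde g_*=0$, we get
\begin{equation}\label{alpha0}
|\alpha'-c|\lesssim\|f\|_{L^1}.
\end{equation}

In Sections \ref{dynamic}--\ref{confinement} we work on an interval $[0,T]$ on which
\begin{equation}\label{boot}
\|wf\|_{L^1}+\eps\le\delta_0\qquad\text{and}\qquad B\le\eps^4 .
\end{equation}

\subsection{A first estimate}

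Let $M:=-\int f$ be the mass lost through $\partial\cD$. In case (R), $M=0$. In case (T), $M'=-\nu\int_{\partial\cD}\partial_{\rm out}\omega\ge0$. The usual balance laws for the impulse and the energy read
\begin{equation}\label{laws}
\int Vf=\Delta V\,|A|\,\nu t,\qquad\frac d{dt}\,\frac12\int\omega\,G\omega=-\nu\int\omega^2 .
\end{equation}
The functional
$$\cF:=-\int\Psi f-\frac12\int f\,Gf$$
is the difference between the values of $\frac12\int\omega G\omega+\int(cV-\mu)\omega$ at $\one_A$ and at $\omega$. So \eqref{laws} and \eqref{kappa} give
\begin{equation}\label{Fprime}
(\cF+\mu M)'=\nu\int\omega^2-c\,\Delta V|A|\,\nu=\kappa\Lambda\nu+O(\nu\|f\|_{L^1}).
\end{equation}

\begin{prop}\label{crude}
Under \eqref{boot},
$$\int d\,|f|+M\lesssim\eps^2,\qquad\|wf\|_{L^1}+|\alpha'-c|\lesssim\eps,\qquad\int_{{\rm supp}\,\chi}|v||f|\lesssim\eps^2\ell .$$
\end{prop}

\begin{proof}
By \eqref{Fprime}, $\cF+\mu M\lesssim\eps^2$. Apply Proposition \ref{coercive} with $\sigma=0$. Its left side is then $\cF$, and $N_0=\int d|f|$. Using \eqref{ortho}, \eqref{boot} and \eqref{laws}, we get $c_1N_0+\mu M\le C\eps^2+CM^2$. In case (T) we have $\mu>0$ and $M\le\delta_0$, so the last term can be absorbed. This proves the first bound. The second follows from \eqref{controls} and \eqref{alpha0}.

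For the third it suffices to estimate $\iint|f(x)||f(x')|\,|x-x'|^{-1}$. Pairs with a point outside $\cT$ contribute $O(\int_{\cT^c}|f|)=O(\eps^2)$. Pairs with $|x-x'|\le\eps$ contribute $O(\eps\|f\|_{L^1})=O(\eps^2)$. For the other pairs, $|x-x'|^{-1}\lesssim(\eps+|\theta-\theta'|)^{-1}$. By Young's inequality their contribution is $O(\ell\|\rho\|_{L^2}^2)=O(\ell\eps^2)$, where $\rho$ is taken with $\sigma=0$.
\end{proof}

\subsection{The entropy estimate}

From now on $r$, $h$ and $N=N_\sigma$ refer to the thickness $\sigma$ of \eqref{profile}. Thus $r=\omega-\omega_{\rm app}$.

\begin{prop}\label{entropy}
Under \eqref{boot}, $N+M\lesssim\eps^3\ell^2$. Consequently
\begin{equation}\label{rbounds}
\|wr\|_{L^1}\lesssim\eps^{3/2}\ell,\qquad\int d\,|r|\lesssim\eps^{5/2}\ell .
\end{equation}
\end{prop}

\begin{proof}
Fix a time $t_1\in(0,T]$, and let $\eps_1,\ell_1$ be the values of $\eps,\ell$ at $t_1$. We prove the estimate at that time.

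\textbf{Step 1: regularizing the entropy.} The slope of $I$ is infinite at $0$, which would spoil the boundary term. So we set
$$s_*:=\eps_1^4,\qquad\omega_*:=s_*+(1-2s_*)\omega,\qquad\cJ:=I(\omega_*)-I(s_*),\qquad L:=I'(s_*).$$
Then $L\lesssim\ell_1^{1/2}$ and $I(s_*)\lesssim\eps_1^2$. Since $I$ is concave and symmetric about $1/2$,
\begin{equation}\label{J}
0\le\cJ\le I(\omega),\qquad\cJ\le L\min(\omega,1-\omega)\le L|f| .
\end{equation}
The function $\omega_*$ solves the linear equation \eqref{moving}. As $I''=-1/I$,
$$\big(\partial_t+(\np\Psi+v)\cdot\nabla-\nu\Delta\big)\cJ=\nu\frac{|\nabla\omega_*|^2}{I(\omega_*)} .$$
Multiply by $\sigma$ and integrate. For $0<t\le t_1$,
$$\frac d{dt}\int\sigma\cJ\ge\int\big(\partial_t\sigma+(\np\Psi+v)\cdot\nabla\sigma+\nu\Delta\sigma\big)\cJ+\nu\int\sigma\frac{|\nabla\omega_*|^2}{I(\omega_*)}-C\eps LM' .$$
The last term accounts for the boundary integral $\nu\int_{\partial\cD}\sigma\,\partial_{\rm out}\cJ$.

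\textbf{Step 2: calibration.} Outside ${\rm supp}\,\chi$ both integrands are nonnegative. On ${\rm supp}\,\chi$ we use \eqref{sigma}. By \eqref{J} and Proposition \ref{crude}, the error terms are bounded by
$$\frac\nu\eps L\int_{{\rm supp}\,\chi}(d+|v|)|f|+\nu\eps L\|f\|_{L^1}\lesssim\nu\eps\ell L .$$
Therefore
$$\frac d{dt}\int\sigma\cJ\ge\nu\int_{{\rm supp}\,\chi}\Big(\frac{|\tilde n|^2I(\omega_*)}\sigma+\frac{\sigma|\nabla\omega_*|^2}{I(\omega_*)}\Big)-C\Big(\nu\eps\ell L+\frac\nu\eps I(s_*)+\eps LM'\Big).$$
The integrand on the right is at least $2\tilde n\cdot\nabla\omega_*$. The field $\tilde n$ is Lipschitz and compactly supported, and $-\int_A{\rm div}\,\tilde n=\kappa\Lambda$ by \eqref{kappa}. Hence
$$2\int\tilde n\cdot\nabla\omega_*=-2(1-2s_*)\int\omega\,{\rm div}\,\tilde n=2\kappa\Lambda+O(\eps+s_*).$$
Now define
$$\cH:=\cF-\int\sigma\cJ+\kappa\Lambda\nu t .$$
By \eqref{Fprime}, the terms of order $\nu$ in $(\cH+\mu M)'$ are $\kappa\Lambda\nu-2\kappa\Lambda\nu+\kappa\Lambda\nu=0$. What remains is
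$$(\cH+\mu M)'\lesssim\nu\eps\ell L+\nu s_*+\frac\nu\eps I(s_*)+\eps LM' .$$
We have $\cH(0)=M(0)=0$, $\int_0^{t_1}\nu\eps^{-1}dt=2\eps_1$ and $M(t_1)\lesssim\eps_1^2$. Integrating in time yields
\begin{equation}\label{Hup}
(\cH+\mu M)(t_1)\lesssim\eps_1^3\ell_1^2 .
\end{equation}

\textbf{Step 3: lower bound at time $t_1$.} In $\cT$, \eqref{breg} and \eqref{J} give $-\Psi f-\sigma\cJ\ge\fb_\sigma-\sigma\mathfrak g(\Psi/\sigma)$. Moreover
$$\int_\cT\sigma\,\mathfrak g(\Psi/\sigma)\,dx\le\frac12\oint\sigma^2d\theta+C\eps^3=\kappa\Lambda\nu t+C\eps^3 .$$
Outside $\cT$, Proposition \ref{crude} gives $\int_{\cT^c}\sigma\cJ\lesssim\eps L\int_{\cT^c}|f|\lesssim\eps^3\ell$. Finally, Lemma \ref{odd} shows that $|Gf_\sigma|\lesssim\eps^2\ell\,w$, so
$$\int fGf-\int rGr=\int(2f-f_\sigma)\,Gf_\sigma=O(\eps^3\ell).$$
Thus $\cH$ is at least the left side of the inequality in Proposition \ref{coercive}, minus $C\eps^3\ell$. The error terms of that proposition are $O(\eps^4)$, by \eqref{ortho}, \eqref{boot}, \eqref{laws} and Proposition \ref{crude}. Hence $\cH\ge c_1N-C\eps^3\ell$. Together with \eqref{Hup} this proves the bound on $N+M$, and \eqref{rbounds} follows from \eqref{controls}.
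\end{proof}

\section{The viscous drift}\label{drift}

\subsection{Moments of the vorticity}

We set
$$e:=\eps^{5/2}\ell+\nu .$$
This quantity increases with $t$. Call a function $p$ \emph{admissible} if $|p|\lesssim w$ on $\cD$, and $p$ is continuous in $\cT$ and $C^2$ up to $\Gamma$ on each side. Let $\|p\|_*$ be the corresponding norm, and define
$$\fm(p):=-\frac\kappa2\oint\big(\partial_y(jp)|_{y=0^+}+\partial_y(jp)|_{y=0^-}\big)\,d\theta .$$

\begin{lem}\label{moments}
For admissible $p$, and for $\varphi$ as in \eqref{weak},
$$\int pf=\langle h,p\rangle+\nu t\,\fm(p)+O(e\|p\|_*),\qquad\iint K_\varphi ff'=O(e\|\varphi\|_{C^2}).$$
\end{lem}

\begin{proof}
By \eqref{rbounds}, $\int pr=\langle h,p\rangle+O(e\|p\|_*)$. The integral of $y(\Phi(y/\sigma)-\one_{y>0})$ over each half-line is $-\sigma^2/4=-\kappa\nu t/2+O(\nu)$. Expanding $jp$ on each side of $y=0$, and using the oddness of $f_\sigma$, we obtain $\int pf_\sigma=\nu t\,\fm(p)+O((\eps^3+\nu)\|p\|_*)$.

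In the double integral write $f=f_\sigma+r$. The terms containing $r$ are $O(\eps\cdot\eps^{3/2}\ell)$. The remaining term is $O(\eps^3\ell)$, by \eqref{K} and Lemma \ref{odd}.
\end{proof}

For a smooth function $g$ on $\Gamma$ we set $X_g(t):=\int\tilde gf(t)$. We write $\cM:=\cL\partial_\theta$.

\begin{prop}\label{speed}
Under \eqref{boot}, $\alpha'=c+\gamma\nu t+O(e)$, where
\begin{equation}\label{gamma}
\gamma:=\lambda_1\,\Delta V\,|A|-\fm\big(\cS\partial_\theta g_*+p_*\big).
\end{equation}
Moreover there is a bounded linear form $\fq$ on $C^5(\Gamma)$, depending only on $A$, such that
\begin{equation}\label{Xg}
X_g'=X_{\cM g}+\nu t\,\fq(g)+O(e\|g\|_{C^5}),\qquad|X_g|\lesssim\eps^{3/2}\ell\,\|g\|_{C^1}.
\end{equation}
\end{prop}

\begin{proof}
By \eqref{weak}, Lemma \ref{moments} and the bound $|\alpha'-c|\|f\|_{L^1}\lesssim\eps|\alpha'-c|$,
\begin{equation}\label{weak2}
X_g'=\int f\,\cW\tilde g-(\alpha'-c)\langle V,\partial_\theta g\rangle+O\big((e+\eps|\alpha'-c|)\|g\|_{C^5}\big).
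\end{equation}
Take first $g=g_*$, so that the left side vanishes. The function $\cW\tilde g_*-p_*$ is admissible and vanishes on $\Gamma$. By \eqref{laws}, $\int p_*f=\lambda_1\Delta V|A|\nu t-\lambda_0M$, and $M\lesssim e$. Lemma \ref{moments} then gives
$$\int f\,\cW\tilde g_*=\big(\lambda_1\Delta V|A|+\fm(\cW\tilde g_*-p_*)\big)\nu t+O(e).$$
By \eqref{jac}, $j\,\np\Psi\cdot\nabla\varphi=\partial_\theta\varphi$ has mean zero for each $y$. Hence
\begin{equation}\label{mzero}
\fm(\np\Psi\cdot\nabla\varphi)=0\quad\text{for every smooth }\varphi ,
\end{equation}
and the coefficient of $\nu t$ above is $\gamma$. Since $\eps^3\lesssim e$, the formula for $\alpha'$ follows.

For general $g$, the functions $\cW\tilde g$ and $\widetilde{\cM g}$ have the same trace on $\Gamma$. So \eqref{weak2} and Lemma \ref{moments} give the first part of \eqref{Xg}, with
$$\fq(g)=\fm\big(\cW\tilde g-\widetilde{\cM g}\big)-\gamma\langle V,\partial_\theta g\rangle .$$
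The second part follows from \eqref{rbounds} and $\int\tilde gf_\sigma=O(\eps^2\|g\|_{C^1})$.
\end{proof}

\subsection{The case of the ellipse}\label{ellipse}

We use \eqref{Psiell}. Let $\varphi=x_1x_2$ and $k=\partial_\theta\varphi=abc\cos2\tau$. Since $V=\frac{a^2+b^2}4+\frac{a^2-b^2}4\cos2\tau$ on $\Gamma$, we have
$$\langle V,k\rangle=|A|(a^2-b^2)/4 .$$
By \eqref{love}, $Sk=\frac c2(a^2+b^2)\cos2\tau$. It follows that
$$\cS k=c(x_1^2-x_2^2)+{\rm const}\ \text{ in }A,\qquad\cL k=p|_\Gamma\ \text{ with }\ p=-2cq\,V+{\rm const}.$$
So we may take $g_*=\varphi|_\Gamma/\langle V,k\rangle$ in Lemma \ref{linear}. By \eqref{gamma} and \eqref{mzero},
$$\langle V,k\rangle\,\gamma=-4cq|A|+\fm(W),\qquad W:=\np\Psi\cdot\nabla\varphi-\cS k-p .$$
The function $W$ vanishes on $\Gamma$. Inside $A$,
$$W=abc\Big(\frac{x_1^2}{a^2}-\frac{x_2^2}{b^2}\Big)-c(x_1^2-x_2^2)+cq|x|^2+{\rm const}=2q\Psi .$$
We claim that $\nabla W$ has no jump across $\Gamma$. Count jumps as outside minus inside, and let $\hat n=n/|n|$. The Hessian of $\Psi$ jumps by $\hat n\otimes\hat n$, so the derivative of $\np\Psi\cdot\nabla\varphi$ along $\hat n$ jumps by $k/|n|$. The derivative of the single layer $\cS k$ along $\hat n$ jumps by the same amount, which proves the claim.

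Hence $\partial_y(jW)=2q$ on both sides of $\Gamma$. By \eqref{kappa}, $\fm(W)=-2q\kappa\Lambda=-2q(1-2c)|A|$. Altogether $\langle V,k\rangle\gamma=-2q|A|$, that is
\begin{equation}\label{gammaell}
\gamma=-\frac{8q}{a^2-b^2}=-\frac8{(a+b)^2}.
\end{equation}

\section{Confinement for rotating patches}\label{confinement}

This section concerns case (R). We may assume $1/2<\beta<5/9$. Our aim is to improve the second inequality in \eqref{boot}.

\begin{prop}\label{confine}
If $\nu$ is small, $T\le\nu^{-\beta}$, and \eqref{boot} holds on $[0,T]$, then $B\le\eps^4/2$ on $[0,T]$.
\end{prop}

\subsection{A non-resonant streamline}

For $-\eta_0<y<0$, let $2\pi/\varpi(y)$ be the period of the flow of $\np\Psi$ on the curve $\Gamma_y=\cT_0\cap\{\Psi=y\}$.

\begin{lem}\label{resolvent}
There are $y_b\in(-\eta_0,-\eta_0/2)$ and $c_2>0$ with the following property. For $k\in\Z\setminus\{0\}$ and $|y-y_b|\le c_2|k|^{-3}$, the operator $\cM+ik\varpi(y)$ is invertible. Its inverse and the first two $y$-derivatives of the inverse are bounded on each $H^s(\Gamma)$, $s\in\mathbb N$, by $C_s|k|^{C_s}$.
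\end{lem}

\begin{proof}
\textbf{Step 1: the frequency is not constant.} Push $\Gamma$ outwards by the flow of $-\nabla\Psi/|\nabla\Psi|^2$. This gives a maximal family of regular level curves $\Gamma_y$, $y_*<y<0$, surrounding $A$. Since $\Psi$ is real analytic outside $\overline A$, the function $\varpi$ is analytic on $(y_*,0)$.

The curves stay in the compact set $\{\Psi\le0\}$. So $y_*$ is finite, and the curves accumulate at a critical point $x_*$ of $\Psi$. Their diameters are bounded below and $|\nabla\Psi(x)|\lesssim|x-x_*|$. The periods $\oint_{\Gamma_y}ds/|\nabla\Psi|$ are therefore unbounded, and $\varpi$ is not constant.

\textbf{Step 2: choice of $y_b$.} By \eqref{Sdec}, $\cM=\cM_0-S_1\partial_\theta$, where $\cM_0$ has symbol $i(\xi-\frac12{\rm sgn}\,\xi)$. Being a bounded perturbation of $\partial_\theta$, the operator $\cM$ has discrete spectrum. By the Borel--Cantelli lemma, almost every $\varpi_b>0$ satisfies, for some $c_3>0$,
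$$|k\varpi_b+\xi-\tfrac12{\rm sgn}\,\xi|\ge c_3k^{-2}\quad\text{and}\quad-ik\varpi_b\notin{\rm spec}\,\cM$$
for all $k\ne0$ and $\xi\in\frac{2\pi}\Lambda\Z$. By Step 1 we can choose $y_b$ so that $\varpi_b=\varpi(y_b)$ has these properties.

\textbf{Step 3: the bounds.} The inverse of $\cM_0+ik\varpi_b$ has norm $O(k^2)$ on $L^2$. Its product with $S_1\partial_\theta$ has norm $O(1/|k|)$. Indeed, the symbol is $\gtrsim|k|$ for $|\xi|\le|k|\varpi_b/2$ and large $k$, and $S_1$ is smoothing, which takes care of the other frequencies. Thus $\|(\cM+ik\varpi_b)^{-1}\|\lesssim k^2$ for large $|k|$, and hence for all $k\ne0$. A Neumann series extends this bound to $|y-y_b|\le c_2|k|^{-3}$.

Finally, $(\cM+ik\varpi)z=g$ reads $\partial_\theta z=g-ik\varpi z+S\partial_\theta z$, and $S\partial_\theta$ is bounded on every $H^s$. This gives the $H^s$ bounds by induction. The $y$-derivatives are controlled by the resolvent identity.
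\end{proof}

\subsection{An almost conserved quantity}

Set
$$\delta:=\frac{5-9\beta}{16},\qquad\zeta:=\nu^\delta,\qquad\varrho:=\eps^{3/2}\ell+\nu .$$
For $t\le\nu^{-\beta}$ and small $\nu$ we have
\begin{equation}\label{small}
t\,e(t)\lesssim\min(t,1)\,\nu^{3\delta},\qquad\varrho=o(\zeta),\qquad\varrho^2\lesssim e .
\end{equation}
The first bound comes from $t\eps^{5/2}=t^{9/4}\nu^{5/4}$. It is the origin of the exponent $5/9$.

Near $\Gamma_{y_b}$ choose an angle $\vartheta\in\R/2\pi\Z$ such that $\np\Psi\cdot\nabla=\varpi(y)\partial_\vartheta$. Let $Z$ be the annulus $\{|y-y_b|<\zeta\}$, which stays at a fixed distance from $A\cup\cT$. Let $\omega_o$ be the restriction of $\omega$ to the complement of $A\cup\cT$. By Proposition \ref{entropy}, $\int\omega_o\lesssim e$. We split the velocity perturbation as
$$v=\np\psi+\np G\omega_o,\qquad\psi:=G(f-\omega_o)+(\alpha'-c)V .$$

\begin{lem}\label{invariant}
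There is a real function $P=\Psi+P_1$ on $[0,T]\times Z$ such that $\|P_1(t)\|_{C^2(Z)}\lesssim\varrho$ and
$$\big(\partial_t+\np(\Psi+\psi)\cdot\nabla\big)P=O(e).$$
\end{lem}

\begin{proof}
For $x$ near $\Gamma_{y_b}$, let $g^x$ be the restriction of $G(x,\cdot)$ to $\Gamma$. We apply Lemma \ref{moments} to $G(x,\cdot)\one_{A\cup\cT}-\widetilde{g^x}$ and to its $x$-derivatives, all of which vanish on $\Gamma$. With Proposition \ref{speed} we obtain
$$\psi(t,x)=X_{g^x}(t)+\nu t\,\psi^0(x)+O(e)\quad\text{in }C^1(Z),$$
where $\psi^0$ is a fixed smooth function. In particular $\|\psi\|_{C^1(Z)}\lesssim\varrho$. Expand
$$g^x=\sum_kg_k(y)e^{ik\vartheta},\qquad\psi^0=\sum_k\psi_k(y)e^{ik\vartheta}.$$
The coefficients decay faster than any power of $k$, in all smooth norms.

Let $k_*:=\zeta^{-1/4}$. For small $\nu$, Lemma \ref{resolvent} applies throughout $Z$ to all $0<|k|\le k_*$. For these $k$ we define
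$$z_k:=ik\varpi\,(\cM+ik\varpi)^{-1}g_k,\qquad\phi_k:=\psi_k-\frac{\fq(z_k)}{ik\varpi},$$
$$P_1:=\sum_{0<|k|\le k_*}\big(X_{z_k(y)}(t)+\nu t\,\phi_k(y)\big)e^{ik\vartheta}.$$
The functions $z_k$ and $\phi_k$, and their first two $y$-derivatives, still decay faster than any power of $k$, uniformly in $\nu$. So $\|P_1\|_{C^2}\lesssim\varrho$ by \eqref{Xg}. The first part of \eqref{Xg} gives
$$(\partial_t+\varpi\partial_\vartheta)P_1=\sum_{0<|k|\le k_*}ik\varpi\big(X_{g_k}+\nu t\,\psi_k\big)e^{ik\vartheta}+O(e)=\varpi\partial_\vartheta\psi+O(e).$$
Here we used that the modes $|k|>k_*$ contribute $O(k_*^{-s})$ for every $s$, hence $O(\nu)$. To conclude, note that $\np\psi\cdot\nabla\Psi=-\varpi\partial_\vartheta\psi$ and $\np\psi\cdot\nabla P_1=O(\varrho^2)=O(e)$.
\end{proof}

\subsection{Proof of Proposition \ref{confine}}

Fix an integer $J\ge10/\delta$. Fix also a smooth nondecreasing function $\Theta$, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. For $1\le i\le J$, set
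$$\chi_i:=\Theta\Big(\frac{2J(y_b-P)}\zeta-i+1\Big)\quad\text{in }Z .$$
Since $\varrho=o(\zeta)$, this function equals $0$ near the inner boundary of $Z$ and $1$ near the outer one. We extend it by these constants. Then $|\nabla\chi_i|\lesssim\zeta^{-1}$ and $|\nabla^2\chi_i|\lesssim\zeta^{-2}$.

Let $\chi_0:=1$ and $M_i:=\int\chi_i\omega$. Let $Z_i\subset Z$ be the region where $0\le2J(y_b-P)/\zeta-i+1\le1$. It contains the supports of the derivatives of $\chi_i$, and on it $\chi_{i-1}=1$ and $\omega=\omega_o$. By \eqref{moving},
$$M_i'=\int\omega\,\big(\partial_t+\np(\Psi+\psi)\cdot\nabla+\nu\Delta\big)\chi_i+\iint K_{\chi_i}\,\omega_o\,\omega_o' .$$
By Lemma \ref{invariant}, the first term is $O(e\zeta^{-1}+\nu\zeta^{-2})M_{i-1}$. The kernel $K_{\chi_i}$ is $O(\zeta^{-2})$, and it vanishes unless one of its two arguments lies in $Z_i$. So the second term is $O(\zeta^{-2}M_{i-1}\int\omega_o)$. Thus
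$$M_i'\le Ce\,\zeta^{-2}M_{i-1},\qquad M_i(0)=0,\qquad M_0=|A| .$$
Since $e$ is increasing, \eqref{small} gives
$$M_J(t)\le|A|\big(Ct\,e(t)\zeta^{-2}\big)^J\lesssim\min(t,1)^2\,\nu^{10}.$$
As $\chi_J=1$ outside $U$, this bounds the mass outside $U$.

Take $R_0$ with $U\subset\{|x|<R_0\}$, and let $Y:=\int(|x|-R_0)_+^2\,\omega$. The field $\np G\omega$ is bounded, and the rotation of the frame does not affect radial weights. Hence
$$Y'\le C(YM_J)^{1/2}+4\nu M_J,\qquad\text{and so}\qquad Y(t)\lesssim(1+t)^2\sup_{[0,t]}M_J .$$
Therefore $B\lesssim M_J+Y\lesssim\min(t,1)^2\nu^8$. For small $\nu$ this is at most $\frac12\nu^2t^2=\frac12\eps^4$. \qed

\section{Stability}

\begin{proof}[Proof of Theorem \ref{main}]
For fixed $\nu$, the bounds \eqref{boot} hold on some initial interval. Indeed $\|wf\|_{L^1}\to0$ as $t\to0$, and $B=o(t^2)$ by the Gaussian bound for the heat equation with bounded drift. Let $T_*\le T_\nu$ be the supremum of the times $T$ such that $\alpha$ is defined and \eqref{boot} holds on $[0,T]$. By \eqref{alpha0} and continuity, this is also true on $[0,T_*]$.

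On this interval Proposition \ref{crude} gives $\|wf\|_{L^1}+\eps\le C\sqrt{\nu T_\nu}$. This is at most $\delta_0/2$, provided $\tau_0$ is small in case (T) and $\nu$ is small in case (R). In case (T) we have $B=0$. In case (R), Proposition \ref{confine} gives $B\le\eps^4/2$. Both inequalities in \eqref{boot} are thus strict at $T_*$, which forces $T_*=T_\nu$.

Now \eqref{main1} follows from \eqref{rbounds}, and \eqref{main2} from Proposition \ref{speed}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{pairs}]
The upper bound follows from Proposition \ref{crude} for $t\le T_\nu$, and from $\int\omega^\nu\le|A|$ for larger $t$.

For $t\le T_\nu$ and any $\alpha$, \eqref{main1} gives
$$\|\omega^\nu(t)-\one_{R_\alpha A}\|_{L^1}\ge\int\omega^\nu(1-\omega^\nu)\ge\int\omega_{\rm app}(1-\omega_{\rm app})-C\eps^{3/2}\ell\gtrsim\eps ,$$
after decreasing $\tau_0$ if necessary. For $t\ge T_\nu$ we use that the enstrophy decreases:
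$$2\|\omega^\nu(t)-\one_{R_\alpha A}\|_{L^1}\ge|A|-\int\omega^\nu(t)^2\ge|A|-\int\omega^\nu(T_\nu)^2\ge\int\omega^\nu(1-\omega^\nu)(T_\nu).$$
The last quantity is $\gtrsim\sqrt{\tau_0}$ by the previous estimate.
\end{proof}

\begin{proof}[Proof of Theorem \ref{kirchhoff}]
The value of $\gamma$ is \eqref{gammaell}. Apply Theorem \ref{main} with some $\beta\in(1/2,5/9)$. For $t\sqrt\nu$ bounded, integrating \eqref{main2} gives
$$|\alpha(t)-\bar\alpha(t)|\lesssim t\,e(t)\lesssim\nu^{1/8}|\log\nu| ,$$
while $\|\omega^\nu(t)-\one_{R_{\alpha(t)}A}\|_{L^1}\lesssim\nu^{1/4}$. This proves the first limit.

If $T^\nu\sqrt\nu\to0$, then $\bar\alpha(t)-ct\to0$ uniformly on $[0,T^\nu]$, and the inviscid limit holds. Otherwise there is $s>0$, with $4s^2/(a+b)^2<\pi$, such that $T^\nu\ge s/\sqrt\nu$ along a sequence $\nu\to0$. At the time $t=s/\sqrt\nu$ we then have
$$\|\omega^\nu(t)-\omega^0(t)\|_{L^1}\longrightarrow\big\|\one_{R_{-4s^2/(a+b)^2}A}-\one_A\big\|_{L^1}>0 .\qedhere$$
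\end{proof}

\begin{thebibliography}{99}\small
\bibitem{AD} H. Abidi, R. Danchin, Optimal bounds for the inviscid limit of Navier--Stokes equations, Asymptot. Anal. 38 (2004).
\bibitem{Arnold} V. I. Arnold, Conditions for nonlinear stability of stationary plane curvilinear flows of an ideal fluid, Dokl. Akad. Nauk SSSR 162 (1965).
\bibitem{BL} D. Bakry, M. Ledoux, L\'evy--Gromov's isoperimetric inequality for an infinite dimensional diffusion generator, Invent. Math. 123 (1996).
\bibitem{Bobkov} S. G. Bobkov, An isoperimetric inequality on the discrete cube, and an elementary proof of the isoperimetric inequality in Gauss space, Ann. Probab. 25 (1997).
\bibitem{Burbea} J. Burbea, Motions of vortex patches, Lett. Math. Phys. 6 (1982).
\bibitem{BNL} G. R. Burton, H. J. Nussenzveig Lopes, M. C. Lopes Filho, Nonlinear stability for steady vortex pairs, Comm. Math. Phys. 324 (2013).
\bibitem{CJ} K. Choi, I.-J. Jeong, Stability and instability of Kelvin waves, arXiv:2204.03199.
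\bibitem{CW} P. Constantin, J. Wu, Inviscid limit for vortex patches, Nonlinearity 8 (1995).
\bibitem{Danchin} R. Danchin, Poches de tourbillon visqueuses, J. Math. Pures Appl. 76 (1997).
\bibitem{DD} M. Dolce, M. Donati, Viscous vortex crystals, arXiv:2602.23134.
\bibitem{DG} M. Dolce, Th. Gallay, The long way of a viscous vortex dipole, arXiv:2407.13562.
\bibitem{FLS} J. Fischer, T. Laux, T. M. Simon, Convergence rates of the Allen--Cahn equation to mean curvature flow: a short proof based on relative entropies, SIAM J. Math. Anal. 52 (2020).
\bibitem{GS} Th. Gallay, V. \v Sver\'ak, Vanishing viscosity limit for axisymmetric vortex rings, arXiv:2301.01092.
\bibitem{HM} T. Hmidi, J. Mateu, Existence of corotating and counter-rotating vortex pairs for active scalar equations, Comm. Math. Phys. 350 (2017).
\bibitem{HMV} T. Hmidi, J. Mateu, J. Verdera, Boundary regularity of rotating vortex patches, Arch. Ration. Mech. Anal. 209 (2013).
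\bibitem{LSZ} J. Liao, F. Sueur, P. Zhang, Zero-viscosity limit of the incompressible Navier--Stokes equations with sharp vorticity gradient, J. Differential Equations 268 (2020).
\bibitem{Love} A. E. H. Love, On the stability of certain vortex motions, Proc. London Math. Soc. 25 (1893).
\bibitem{MP} C. Marchioro, M. Pulvirenti, \emph{Mathematical theory of incompressible nonviscous fluids}, Springer, 1994.
\bibitem{Masmoudi} N. Masmoudi, Remarks about the inviscid limit of the Navier--Stokes system, Comm. Math. Phys. 270 (2007).
\bibitem{RY} P. B. Rhines, W. R. Young, How rapidly is a passive scalar mixed within closed streamlines?, J. Fluid Mech. 133 (1983).
\bibitem{Schochet} S. Schochet, The weak vorticity formulation of the 2-D Euler equations and concentration-cancellation, Comm. Partial Differential Equations 20 (1995).
\bibitem{Sueur} F. Sueur, Vorticity internal transition layers for the Navier--Stokes equations, arXiv:0812.2145. See also Viscous profiles of vortex patches, J. Inst. Math. Jussieu 14 (2015).
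\bibitem{Tang} Y. Tang, Nonlinear stability of vortex patches, Trans. Amer. Math. Soc. 304 (1987).
\bibitem{Wan} Y.-H. Wan, The stability of rotating vortex patches, Comm. Math. Phys. 107 (1986).
\end{thebibliography}

\end{document}
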